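\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M^{3\times3}}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\Hs}{\mathcal H^2}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title[Stable everted states of thin shells]{Stable everted states of thin shells of arbitrary shape in 3D nonlinear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every sufficiently thin elastic shell whose mid-surface has a point of positive Gauss curvature is bistable: in the absence of loads, its three-dimensional energy has a local minimizer which is not a rigid motion. This deformation is a smooth solution of the traction-free equilibrium equations, and it is minimal in an $L^1$ neighbourhood whose size does not depend on the thickness. No symmetry of the shell and no convexity of the stored energy are assumed. We prove injectivity in several cases, and deduce that a homogeneous body diffeomorphic to a ball can have arbitrarily many stable unloaded configurations. The method also yields stable injective eversions of thin isotropic spherical caps and of thin isotropic tubes of any length.
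\end{abstract}
\maketitle

\section{Introduction}
Eversion is one of the oldest examples of nonuniqueness in nonlinear elasticity: a thin rubber cap or tube can be turned inside out, and it then stays so with no force applied (see \cite{Tr}). For complete spherical shells and for infinite tubes, symmetry reduces the equilibrium equations to an ordinary differential equation, and everted solutions were obtained in this way in \cite{E,An,Sz}. Shells with a free edge have been studied within approximate theories, such as the shallow shell equations \cite{Sr} and axisymmetric models of caps \cite{SV}. We refer to \cite{Po} for the role of mirror reflections in shell buckling, and to \cite{TJHV} for experiments and computations.

What one observes, however, is a \emph{stable} state, that is, a local minimizer of the energy which is not a global one. Finding general methods that produce such minimizers is part of Problem 9 in Ball's list \cite{B2}. The known methods exploit either homotopy classes, in domains with nontrivial topology and with prescribed boundary displacement \cite{PS,Ta}, or stored energies with incompatible wells \cite{BJ}. Neither applies to a cap with free boundary made of a material with a single well. To our knowledge, the existence of a non-rigid local minimizer of the three-dimensional energy has not been established in the literature even for a hemisphere.

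In this paper we solve this problem for thin shells of any shape having an elliptic point. Let $S\subset\R^3$ be a smooth compact surface, with or without boundary, and let $\Omega_h$ be the shell of thickness $2h$ around $S$, with its rim rounded off. We consider the energy
$$E_h(y):=\frac1{h^3}\int_{\Omega_h}W(\nabla y)\,dx,\qquad y\in W^{1,2}(\Omega_h;\R^3),$$
with no loads and no boundary conditions. The density $W$ is frame-indifferent, smooth near $SO(3)$, and bounded from below by a multiple of the squared distance from $SO(3)$. It may be anisotropic, it may be infinite on matrices with nonpositive determinant, and it need not be quasiconvex.

Assume that the Gauss curvature of $S$ is positive at some point. In Theorems \ref{thm:local} and \ref{thm:main} we show that for small $h$ there is a deformation $y_h\in C^\infty(\overline\Omega_h;\R^3)$, with uniformly small strain, such that
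\begin{equation}\label{EL}
\operatorname{div}DW(\nabla y_h)=0\quad\text{in }\Omega_h,\qquad DW(\nabla y_h)\,n=0\quad\text{on }\partial\Omega_h,
\end{equation}
where $n$ is the outer normal, and such that $E_h(y_h)$ tends to a positive limit. Moreover,
$$E_h(y)\ge E_h(y_h)\qquad\text{whenever}\quad\frac1h\int_{\Omega_h}|y-y_h|\,dx\le c,$$
with $c>0$ independent of $h$, and the barrier of $E_h$ between $y_h$ and the rigid motions tends to infinity as $h\to0$.

The map $y_h$ is always an orientation-preserving local diffeomorphism. We prove that it is injective for isotropic shells cut out of a sphere and for closed shells of positive curvature (Theorem \ref{thm:sphere}). A plate with $k$ shallow bumps has at least $2^k$ smooth injective local minimizers, pairwise non-congruent (Theorem \ref{thm:bumps}). Circular tubes have no elliptic points, but a separate argument gives them a stable injective everted state as well (Theorem \ref{thm:tube}). For a general surface we do not exclude that distant parts of the everted shell overlap; for polyconvex materials a version with self-contact is given in Remark \ref{rem:CN}. We do not estimate the admissible thickness, and we do not claim that the minimizers are isolated up to rigid motions.

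The proof starts from the rigidity estimate of Friesecke, James and M\"uller \cite{FJM} and from the $\Gamma$-convergence of $E_h$ to a bending energy on $W^{2,2}$ isometric immersions of $S$, due to Friesecke, James, Mora and M\"uller \cite{FJMM}. Hornung and Vel\v{c}i\'c \cite{HV}, building on work of \v{S}ver\'ak \cite{Sv}, proved that these immersions are smooth where the Gauss curvature is positive. We observe that the sign of the mean curvature there is a weakly continuous discrete invariant. It disconnects the sublevel sets of $E_h$ for small $h$, and so takes the place of a homotopy class.

The passage from a $\Gamma$-limit to local minimizers goes back to Kohn and Sternberg \cite{KS}. Their argument needs lower semicontinuity, which may fail here, and it gives neither regularity nor \eqref{EL}. We therefore show that almost minimizers do not concentrate energy, and that for such deformations one step of Moreau's proximal map \cite{Mo} can be carried out by a contraction argument in $W^{2,6}$, uniformly in $h$. The idea of identifying a perturbative solution with an energy minimizer is found in \cite{Z}, and was combined with the rigidity estimate in \cite{SS}, in both cases on a fixed domain.

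The plan is the following. Section \ref{sec:prel} contains the hypotheses and the notation. In Section \ref{sec:comp} we prove compactness, energy bounds and the absence of concentration, and in Section \ref{sec:reg} we study the proximal step. Local minimizers are constructed in Section \ref{sec:loc}. Section \ref{sec:bist} contains the bistability theorem and the examples.

\section{Preliminaries and formulation of the problem}\label{sec:prel}
Let $S\subset\R^3$ be a compact, connected, oriented, embedded $C^\infty$ surface with smooth, possibly empty, boundary. We denote by $\nu$ its unit normal, by $\Pi:=\nabla\nu$ its shape operator and by $K:=\det\Pi$ its Gauss curvature. Linear maps defined on $T_pS$ are extended by zero on $\nu(p)$ when necessary. A \emph{rigid motion} is a map $x\mapsto Rx+b$ with $R\in SO(3)$. The letters $c,C$ denote positive constants independent of $h$, and $h$ is always assumed to be small.

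We prolong $S$ slightly across $\partial S$ to a surface $\widetilde S$. Let $s$ be a smooth function on $\widetilde S$, negative in $S\setminus\partial S$ and positive outside $S$, which is the signed geodesic distance near $\partial S$. If $\partial S=\emptyset$ we take $\widetilde S=S$ and $s=-1$. We fix a smooth open convex set $P\subset(-\infty,1)\times(-1,1)$ containing $(-\infty,0]\times(-1,1)$, which describes the profile of the rim, and we define
$$\Omega_h:=\{p+ht\nu(p):\ p\in\widetilde S,\ (s(p)/h,t)\in P\}.$$
For $U\subset S$ we put $U^h:=\{p+ht\nu(p):p\in U,\ |t|<1\}\subset\Omega_h$. To a map $y$ on $\Omega_h$ we associate
$$\hat y(p,t):=y(p+ht\nu(p)),\qquad(p,t)\in\Sigma:=S\times(-1,1).$$
Maps on $S$ are regarded as maps on $\Sigma$ independent of $t$, and $d$ denotes the distance in $L^1(\Sigma;\R^3)$.

\medskip\noindent{\bf The elastic energy}\\
We assume that $W:\M\to[0,+\infty]$ is a Borel function such that
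\begin{itemize}
\item[(H1)] $W(RF)=W(F)$ for every $R\in SO(3)$ and $F\in\M$,
\item[(H2)] $W(Id)=0$ and $W(F)\ge c_1\dist^2(F,SO(3))$ for every $F$, with $c_1>0$,
\item[(H3)] $W$ is of class $C^\infty$ in a neighbourhood of $SO(3)$.
\end{itemize}
The quadratic form $Q(H):=\frac12D^2W(Id)[H,H]$ depends only on $\sym H$, and $Q(H)\ge c_1|\sym H|^2$. For a Borel set $A\subset\R^3$ we write
$$E_h(y;A):=\frac1{h^3}\int_{\Omega_h\cap A}W(\nabla y)\,dx,\qquad E_h(y):=E_h(y;\R^3).$$

\medskip\noindent{\bf The bending energy}\\
Let $\A$ be the set of isometric immersions $u\in W^{2,2}(S;\R^3)$. For $u\in\A$ let $R_u\in W^{1,2}(S;SO(3))$ be the field of rotations with $\partial_\tau u=R_u\tau$ for every tangent vector $\tau$, and let
$$\Pi_u:=R_u^T\nabla(R_u\nu),\qquad\kappa_u:=\Pi_u-\Pi.$$
These are symmetric endomorphisms of the tangent plane. The Gauss formula and the Theorema Egregium hold almost everywhere for $u\in\A$ (see \cite[Section 2.1]{HV}). They give
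\begin{equation}\label{gauss}
\det\Pi_u=K,\qquad R_u^T\partial_\tau R_u=(\kappa_u\tau)\otimes\nu-\nu\otimes(\kappa_u\tau).
\end{equation}
Hence $|\nabla R_u|^2=2|\kappa_u|^2$. If $\Pi_u=\Pi_v$, then $R_uR_v^T$ is constant, so that $u$ and $v$ differ by a rigid motion. A \emph{mirror image} of $S$ is a map $u(p)=Jp+b$ with $J\in O(3)$, $\det J=-1$. It satisfies $R_u\nu=-J\nu$ and $\Pi_u=-\Pi$.

For a linear map $G:T_pS\to\R^3$ let $Q_2(p,G):=\min_{a\in\R^3}Q(G+a\otimes\nu(p))$. This is a nonnegative quadratic form in $G$. The bending energy is
\begin{equation}\label{defI}
I(u):=\int_Sq_u\,d\Hs,\qquad q_u:=\tfrac23Q_2(\cdot,\kappa_u)\ge\tfrac23c_1|\kappa_u|^2 .
\end{equation}
By \eqref{gauss} and \eqref{defI}, if $I(u_n)$ is bounded then, up to translations and subsequences, there is $u\in\A$ with
\begin{equation}\label{cptI}
u_n\rightharpoonup u\text{ in }W^{2,2},\quad R_{u_n}\rightharpoonup R_u\text{ in }W^{1,2},\quad\Pi_{u_n}\rightharpoonup\Pi_u\text{ in }L^2,\quad I(u)\le\liminf_n I(u_n).
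\end{equation}

\begin{definition}
A nonempty set $\K\subset\A$, invariant under rigid motions, is a \emph{well} of level $m$ and radius $\rho>0$ if $I=m$ on $\K$ and every $u\in\A$ with $I(u)\le m$ and $d(u,\K)\le2\rho$ belongs to $\K$.
\end{definition}

\noindent{\bf Change of scale and covering by cells}\\
Let $D_h:=h^{-1}\Omega_h$. If $w(x):=h^{-1}y(hx)$, then
\begin{equation}\label{scale}
E_h(y)=\int_{D_h}W(\nabla w)\,dx.
\end{equation}
The domains $D_h$ are uniformly smooth: in balls of a fixed radius centred on $\partial D_h$ they are subgraphs of functions whose derivatives of every order are bounded independently of $h$. Hence there is $r>0$, independent of $h$, such that for every $a\in\overline D_h$ the set $B_r(a)\cap D_h$ is contained in an open subset of $D_h$ which is a bi-Lipschitz image of the unit cube, with uniform constants.

We choose a maximal $r/4$-separated family $(a_i)$ in $\overline D_h$, and we call the corresponding sets $\omega_i\supset B_r(a_i)\cap D_h$ \emph{cells}. Each cell meets a bounded number of other cells, and the Poincar\'e and Sobolev inequalities hold on the cells with uniform constants. We also fix a smooth partition of unity $(\chi_i)$ on $\overline D_h$, with $\chi_i$ supported in $B_{r/2}(a_i)$ and with uniformly bounded derivatives.

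\section{Compactness results and energy bounds}\label{sec:comp}
We begin by recalling the rigidity estimate \cite[Theorem 3.1]{FJM}; for the uniformity of the constant see also \cite{FJM2}.

\begin{theorem}\label{thm:FJM}
Let $\omega\subset\R^3$ be a bi-Lipschitz image of the unit cube. For every $w\in W^{1,2}(\omega;\R^3)$ there is $R\in SO(3)$ with
$$\|\nabla w-R\|_{L^2(\omega)}\le C\|\dist(\nabla w,SO(3))\|_{L^2(\omega)},$$
where $C$ depends only on the bi-Lipschitz constant.
\end{theorem}

\begin{lemma}\label{lem:smooth}
Let $w\in W^{1,2}(D_h;\R^3)$ and set
$$e_i:=\sum_{j:\ \omega_j\cap\omega_i\ne\emptyset}\ \int_{\omega_j}\dist^2(\nabla w,SO(3))\,dx.$$
There are rigid motions $g_i(x)=R_ix+b_i$ and a map $\bar w\in C^\infty(\overline D_h;\R^3)$ such that
\begin{equation}\label{approx}
\|w-g_i\|^2_{W^{1,2}(\omega_i)}+\|\bar w-g_i\|^2_{C^3(\omega_i)}\le Ce_i\qquad\text{for every }i.
\end{equation}
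\end{lemma}
\begin{proof}
Theorem \ref{thm:FJM} and the Poincar\'e inequality provide $g_i$ with
$\|w-g_i\|^2_{W^{1,2}(\omega_i)}\le C\int_{\omega_i}\dist^2(\nabla w,SO(3))$. Let $\bar w:=\sum_j\chi_jg_j$. If $x\in\omega_i$ lies in the support of $\chi_j$, then $\omega_i\cap\omega_j$ contains $\omega_i\cap B_{r/2}(x)$, and hence a ball of fixed radius. The $L^2$ norm of the affine map $g_j-g_i$ on this ball is at most $Ce_i^{1/2}$, so the same bound holds for its $C^3$ norm on $\omega_i$. Since $\bar w-g_i=\sum_j\chi_j(g_j-g_i)$, the lemma follows.
\end{proof}

Given $y_h\in W^{1,2}(\Omega_h;\R^3)$, we apply the lemma to $w(x)=h^{-1}y_h(hx)$ and define
\begin{equation}\label{defuh}
\bar y_h(x):=h\bar w(x/h),\qquad u_h:=\bar y_h|_S,\qquad F_h:=(\nabla\bar y_h)|_S,
\end{equation}
so that $\partial_\tau u_h=F_h\tau$. On $h\omega_i$ we have $h^2|\nabla^2\bar y_h|^2+\dist^2(\nabla\bar y_h,SO(3))\le Ce_i$, and $\Hs(S\cap h\omega_i)\le Ch^2$. Summing over the cells which meet a ball $B_\ell(a)$, and using (H2), we obtain
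\begin{equation}\label{locF}
\int_{S\cap B_\ell(a)}\big(|\nabla F_h|^2+h^{-2}\dist^2(F_h,SO(3))\big)\,d\Hs\le CE_h(y_h;B_{\ell+Ch}(a)).
\end{equation}
In the same way,
\begin{equation}\label{globF}
\int_{\Omega_h}\big(h^{-2}|y_h-\bar y_h|^2+|\nabla y_h-\nabla\bar y_h|^2+h^2|\nabla^2\bar y_h|^2\big)\,dx\le Ch^3E_h(y_h).
\end{equation}

The next statement is essentially the main result of \cite{FJMM}. We include the proof because we need it in localized form and for shells with a rim.

\begin{theorem}\label{thm:gamma}
{\rm(i)} Let $h\to0$ along a sequence and let $E_h(y_h)\le C$. Up to translations and subsequences, there is $u\in\A$ such that $\hat y_h\to u$ in $L^2(\Sigma;\R^3)$, $u_h\to u$ uniformly on $S$, and
\begin{equation}\label{liminf}
\liminf_{h\to0}E_h(y_h;U^h)\ge\int_Uq_u\,d\Hs\qquad\text{for every relatively open }U\subset S.
\end{equation}
{\rm(ii)} Assume that
\begin{equation}\label{upper}
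W(F)\le C\dist^2(F,SO(3))\qquad\text{for every }F\in\M.
\end{equation}
Then for every $u\in\A$ and $\eta>0$ there are deformations $y_h$ with $d(\hat y_h,u)\to0$ and $\limsup_hE_h(y_h)\le I(u)+\eta$.
\end{theorem}
\begin{proof}
(i) We translate $y_h$ so that $u_h$ has mean zero. By \eqref{locF}, along a subsequence $F_h\rightharpoonup R$ in $W^{1,2}$, with $R\in SO(3)$ a.e., and $u_h\rightharpoonup u$ in $W^{2,2}$, hence uniformly. Thus $u\in\A$ and $R=R_u$. Integrating along the normal segments and using \eqref{globF}, we find
$$\|\hat y_h-u_h\|_{L^2(\Sigma)}+\|\widehat{\nabla y_h}-F_h\|_{L^2(\Sigma)}\le Ch.$$
Let $R_h(p)$ be a measurable choice of a rotation nearest to $F_h(p)$, and define $G_h$ by $\widehat{\nabla y_h}=R_h(Id+hG_h)$. Then $R_h\to R$ in $L^2(S)$ and, along a subsequence, $G_h\rightharpoonup G$ in $L^2(\Sigma)$. For a smooth tangent field $\tau$,
$$\partial_\tau\hat y_h=R_h(Id+hG_h)(Id+ht\Pi)\tau,\qquad\partial_t\hat y_h=hR_h(Id+hG_h)\nu.$$
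Since $\partial_t$ and $\partial_\tau$ commute, in the sense of distributions we have
$$\partial_t\big[R_h(G_h+t\Pi+htG_h\Pi)\tau\big]=\partial_\tau\big[R_h(Id+hG_h)\nu\big].$$
In the limit, $R(\partial_tG+\Pi)\tau=R\Pi_u\tau$. Thus the restriction of $G(p,t)$ to $T_pS$ has the form $G_0(p)+t\kappa_u(p)$.

Let $G_h'$ be equal to $G_h$ where $|G_h|\le h^{-1/2}$ and to zero elsewhere. Then $G_h'\rightharpoonup G$ in $L^2$, and (H1), (H3) give $h^{-2}W(\widehat{\nabla y_h})\ge Q(G_h')-Ch^{1/2}|G_h'|^2$. The volume element is $h(1+O(h))\,d\Hs dt$, and therefore
$$\liminf_hE_h(y_h;U^h)\ge\int_U\int_{-1}^1Q(G)\ge\int_U\int_{-1}^1Q_2(\cdot,G_0+t\kappa_u)\ge\int_Uq_u .$$

(ii) We extend $u$ and $N:=R_u\nu$ to maps in $W^{2,2}(\widetilde S)$ and $W^{1,2}(\widetilde S)$, respectively. Let $F\in W^{1,2}(\widetilde S;\M)$ be given by $F\tau=\partial_\tau u$, $F\nu=N$. For $\beta\in C^\infty(\R^3;\R^3)$ we set
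$$y_h(p+ht\nu(p)):=u(p)+htN(p)+\tfrac12h^2t^2\beta(p).$$
Then $d(\hat y_h,u)\to0$ and
$$\nabla y_h=F+ht(\nabla N-F\Pi+\beta\otimes\nu)+O(h^2)(1+|F|+|\nabla N|).$$
On $S$ we have $F=R_u$. By \eqref{upper} and dominated convergence,
$$E_h(y_h;S^h)\to\frac23\int_SQ(\kappa_u+R_u^T\beta\otimes\nu)\,d\Hs,$$
and by density $\beta$ can be chosen so that the limit is at most $I(u)+\eta$. The function $\dist(F,SO(3))$ belongs to $W^{1,2}(\widetilde S)$ and vanishes on $S$. By the Poincar\'e inequality in the collar $\{0<s<h\}$, the energy of the rim $\Omega_h\setminus S^h$ is at most
$$C\int_{\{0<s<h\}}\big(h^{-2}\dist^2(F,SO(3))+1+|F|^2+|\nabla F|^2\big)\le C\int_{\{0<s<h\}}\big(1+|F|^2+|\nabla F|^2\big),$$
which tends to zero.
\end{proof}

By \eqref{scale}, a bound on $E_h$ is compatible with strains of order one in a few cells. This does not happen for almost minimizers in a well.

\begin{lemma}\label{lem:noconc}
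Let $\K$ be a well of level $m$ and radius $\rho$. Let $h\to0$ along a sequence, and assume that $d(\hat y_h,\K)\le2\rho$ and $\limsup_hE_h(y_h)\le m$. Then every limit $u$ given by Theorem \ref{thm:gamma}(i) belongs to $\K$, $E_h(y_h)\to m$, $d(\hat y_h,\K)\to0$, and
\begin{equation}\label{noconc}
\sup_{a\in\R^3}E_h(y_h;B_{\ell_h}(a))\to0\qquad\text{whenever }\ell_h\to0.
\end{equation}
In particular, the numbers $e_i$ associated with $h^{-1}y_h(h\,\cdot)$ satisfy $\max_ie_i\to0$.
\end{lemma}
\begin{proof}
A limit $u$ satisfies $I(u)\le m$ and $d(u,\K)\le2\rho$, so that $u\in\K$ and $I(u)=m$. As this applies to every subsequence, the first three assertions follow.

If \eqref{noconc} fails, then along a subsequence $E_h(y_h;B_{\ell_h}(a_h))\ge\eta>0$ with $a_h\to a\in S$. Fix $\ell>0$ and let $U:=S\setminus\overline B_\ell(a)$. For small $h$ the sets $U^h$ and $B_{\ell_h}(a_h)$ are disjoint, and \eqref{liminf} gives
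$$\eta\le m-\int_Uq_u\,d\Hs=\int_{S\cap\overline B_\ell(a)}q_u\,d\Hs .$$
This is false for small $\ell$. Finally, $e_i\le CE_h(y_h;B_{Ch}(ha_i))$.
\end{proof}

\section{Construction of a regular competitor}\label{sec:reg}
We now show that a deformation with small energy in every cell can be replaced by a nearby one whose strain is small pointwise and whose energy is not larger. The total energy need not be small, and the rotations $R_i$ may vary by a large amount over $D_h$.

\begin{theorem}\label{thm:prox}
There are $\delta_0>0$ and $C$, independent of $h$, with the following property. Let $w,e_i,g_i$ be as in Lemma \ref{lem:smooth}, and assume that $\delta:=\max_ie_i^{1/2}\le\delta_0$. Then the functional
$$\mathcal J_w(z):=\int_{D_h}\Big(W(\nabla z)+\frac12|z-w|^2\Big)dx$$
has a unique minimizer $z$ in $W^{1,2}(D_h;\R^3)$. It satisfies
\begin{equation}\label{W26}
\|z-g_i\|_{W^{2,6}(\omega_i)}+\|z-g_i\|_{C^1(\overline\omega_i)}\le C\delta\qquad\text{for every }i,
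\end{equation}
its gradient takes values in a fixed compact set near which $W$ is smooth, and
\begin{equation}\label{weak}
\int_{D_h}\big(DW(\nabla z):\nabla\varphi+(z-w)\cdot\varphi\big)\,dx=0\qquad\text{for every }\varphi\in W^{1,2}(D_h;\R^3).
\end{equation}
\end{theorem}
\begin{proof}
We first prove a coercivity inequality, then solve \eqref{weak}, and finally show that the solution is the minimizer.

\smallskip\noindent\emph{Step 1: coercivity.}
Fix $\ep_0>0$ such that $W$ is smooth near the closed $2\ep_0$-neighbourhood of $SO(3)$. Let $R\in SO(3)$ and $|F-R|\le\eta\le\ep_0$. We claim that for every $H\in\M$
\begin{equation}\label{pointwise}
B(F,H):=W(F+H)-W(F)-DW(F):H\ge\frac{c_1}2\dist^2(R+H,SO(3))-C_1\eta|H|^2 .
\end{equation}
If $|H|\le\ep_0$, Taylor's formula gives $|B(F,H)-B(R,H)|\le C\eta|H|^2$. Since $B(R,H)=W(R+H)$, the claim follows from (H2). If $|H|>\ep_0$, we use
$$W(F+H)\ge\frac{c_1}2\dist^2(R+H,SO(3))-c_1\eta^2,\qquad W(F)\le C\eta^2,\qquad|DW(F)|\le C\eta,$$
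and note that $\eta^2+\eta|H|\le C\eta|H|^2$. This proves \eqref{pointwise}.

Let now $\varphi\in W^{1,2}(D_h;\R^3)$. Theorem \ref{thm:FJM}, applied to $R_ix+\varphi$, gives a matrix $A$ with $\|\nabla\varphi-A\|_{L^2(\omega_i)}\le C\|\dist(R_i+\nabla\varphi,SO(3))\|_{L^2(\omega_i)}$. By the Poincar\'e inequality, for a suitable $b\in\R^3$,
$$|A|\le C\|Ax+b\|_{L^2(\omega_i)}\le C\big(\|\varphi\|_{L^2(\omega_i)}+\|\nabla\varphi-A\|_{L^2(\omega_i)}\big).$$
Therefore
\begin{equation}\label{cellkorn}
\|\varphi\|^2_{W^{1,2}(\omega_i)}\le C\int_{\omega_i}\big(\dist^2(R_i+\nabla\varphi,SO(3))+|\varphi|^2\big)\,dx.
\end{equation}
Suppose that $F:D_h\to\M$ satisfies $|F-R_i|\le\eta$ on $\omega_i$ for every $i$. By \eqref{pointwise} the function $B(F,\nabla\varphi)+C_1\eta|\nabla\varphi|^2$ is nonnegative, and it controls the first term on the right of \eqref{cellkorn}. Summing over $i$ we get
$$\|\varphi\|^2_{W^{1,2}(D_h)}\le C\int_{D_h}\Big(B(F,\nabla\varphi)+C_1\eta|\nabla\varphi|^2+\frac12|\varphi|^2\Big)dx.$$
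Hence there is $\eta_0>0$, independent of $h$, such that for $\eta\le\eta_0$
\begin{equation}\label{coerc}
\int_{D_h}\Big(B(F,\nabla\varphi)+\frac12|\varphi|^2\Big)dx\ge c\|\varphi\|^2_{W^{1,2}(D_h)}\qquad\text{for every }\varphi\in W^{1,2}(D_h;\R^3).
\end{equation}

\smallskip\noindent\emph{Step 2: the linear problem.}
We write $[v]_k:=\max_i\|v\|_{W^{k,6}(\omega_i)}$ and $\mathbb C:=D^2W(\nabla\bar w)$. By \eqref{approx}, if $\delta_0$ is small we may use \eqref{coerc} with $F=\nabla\bar w$. Replacing $\varphi$ by $\ep\varphi$, with $\varphi$ smooth, letting $\ep\to0$ and arguing by density, we obtain
\begin{equation}\label{lincoerc}
\int_{D_h}\big(\mathbb C\nabla\varphi:\nabla\varphi+|\varphi|^2\big)\,dx\ge c\|\varphi\|^2_{W^{1,2}(D_h)} .
\end{equation}
Thus, for $f\in L^6(D_h;\R^3)$ and $G\in W^{1,6}(D_h;\M)$, there is a unique $v\in W^{1,2}(D_h;\R^3)$ such that
\begin{equation}\label{linear}
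\int_{D_h}(\mathbb C\nabla v:\nabla\varphi+v\cdot\varphi)\,dx=\int_{D_h}(f\cdot\varphi+G:\nabla\varphi)\,dx\qquad\text{for every }\varphi\in W^{1,2}(D_h;\R^3).
\end{equation}
We claim that
\begin{equation}\label{ulest}
[v]_2\le C([f]_0+[G]_1).
\end{equation}
Fix $i$, let $\zeta(x):=e^{-\vartheta|x-a_i|}$ with $0<\vartheta\le1$, and take $\varphi=\zeta^2v$ in \eqref{linear}. Since $\mathbb C$ is symmetric,
$$\mathbb C\nabla v:\nabla(\zeta^2v)=\mathbb C\nabla(\zeta v):\nabla(\zeta v)-\mathbb C(v\otimes\nabla\zeta):(v\otimes\nabla\zeta).$$
As $|\nabla\zeta|\le\vartheta\zeta$, inequality \eqref{lincoerc} yields
$$c\|\zeta v\|^2_{W^{1,2}}\le C\vartheta^2\|\zeta v\|_{L^2}^2+C\big(\|\zeta f\|_{L^2}+\|\zeta G\|_{L^2}\big)\|\zeta v\|_{W^{1,2}} .$$
We fix $\vartheta$ so small that the first term on the right can be absorbed. The points $a_j$ are $r/4$-separated in $\R^3$, so that $\sum_je^{-2\vartheta|a_j-a_i|}\le C$. It follows that
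\begin{equation}\label{H1loc}
\|v\|_{W^{1,2}(\omega_i)}\le C([f]_0+[G]_0).
\end{equation}

Now \eqref{linear} is the weak form of
$$-\operatorname{div}(\mathbb C\nabla v)+v=f-\operatorname{div}G\quad\text{in }D_h,\qquad(\mathbb C\nabla v)n=Gn\quad\text{on }\partial D_h.$$
The tensors $D^2W(R)$, $R\in SO(3)$, form a compact set. They are strongly elliptic and satisfy the complementing condition for the traction problem, because $Q$ is positive definite on symmetric matrices. The field $\mathbb C$ stays within $C\delta$ of this set and is bounded in $C^2$, and $D_h$ is uniformly smooth. The local $W^{2,p}$ regularity and estimates for elliptic systems, in the interior and at the boundary (\cite{ADN}; see \cite[Chapter III]{V} for the traction problem), therefore hold with uniform constants:
$$\|v\|_{W^{2,6}(B_{r/2}(a_i)\cap D_h)}\le C\big(\|f\|_{L^6(\omega_i)}+\|G\|_{W^{1,6}(\omega_i)}+\|v\|_{W^{1,2}(\omega_i)}\big).$$
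Every cell is covered by a bounded number of the balls $B_{r/2}(a_j)$. Together with \eqref{H1loc}, this proves \eqref{ulest}.

\smallskip\noindent\emph{Step 3: the nonlinear problem.}
The map $z=\bar w+v$ solves \eqref{weak} if and only if $v$ solves \eqref{linear} with
$$f=w-\bar w,\qquad G=G(v):=\mathbb C\nabla v-DW(\nabla\bar w+\nabla v).$$
By \eqref{approx}, the embedding $W^{1,2}(\omega_i)\subset L^6(\omega_i)$ and the equality $DW(R_i)=0$, we have $[f]_0+[G(0)]_1\le C\delta$. Moreover,
$$G(v)-G(v')=\int_0^1\big(D^2W(\nabla\bar w)-D^2W(\nabla\bar w+\theta\nabla v+(1-\theta)\nabla v')\big)\,d\theta\ (\nabla v-\nabla v').$$
The space $W^{1,6}(\omega_i)$ is an algebra and embeds in $C^0(\overline\omega_i)$, with uniform constants. Hence, if $[v]_2$ and $[v']_2$ are small,
$$[G(v)-G(v')]_1\le C([v]_2+[v']_2)\,[v-v']_2 .$$
By \eqref{ulest}, the map which sends $v$ to the solution of \eqref{linear} with data $(f,G(v))$ is a contraction of the ball $\{[v]_2\le C_2\delta\}$ into itself, for a suitable $C_2$ and for $\delta_0$ small. Its fixed point gives a solution $z$ of \eqref{weak} satisfying \eqref{W26}.

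\smallskip\noindent\emph{Step 4: minimality.}
After decreasing $\delta_0$, we have $|\nabla z-R_i|\le\min\{\eta_0,\ep_0\}$ on $\omega_i$. By \eqref{weak} and \eqref{coerc}, for every $\varphi\in W^{1,2}(D_h;\R^3)$,
$$\mathcal J_w(z+\varphi)-\mathcal J_w(z)=\int_{D_h}\Big(B(\nabla z,\nabla\varphi)+\frac12|\varphi|^2\Big)dx\ge c\|\varphi\|^2_{W^{1,2}(D_h)} .$$
Thus $z$ is the unique minimizer.
\end{proof}

\section{Existence and convergence of local minimizers}\label{sec:loc}
In this section we show that every well of the bending energy gives rise to smooth local minimizers of $E_h$. To prove injectivity we shall use the following variant of a known bi-Lipschitz estimate for $W^{2,2}$ surfaces (compare \cite{MS} and \cite[Section 2.2]{HV}).

\begin{lemma}\label{lem:chord}
There is a constant $C_S$ with the following property. Let $v\in W^{2,2}(S;\R^3)$ and $F\in W^{1,2}(S;\M)$ satisfy $\partial_\tau v=F\tau$ and $\dist(F,SO(3))\le\delta$ a.e. Then for $p,p'\in S$ and $\ell:=|p-p'|$,
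$$|v(p)-v(p')|\ge\big(1-\delta-C_S\|\nabla F\|_{L^2(S\cap B_{C_S\ell}(p))}\big)\,\ell .$$
The same constant works for all graphs of smooth $1$-Lipschitz functions over a closed unit disc.
\end{lemma}
\begin{proof}
The points $p,p'$ lie in a set $V\subset S\cap B_{C\ell}(p)$ which, if $\ell$ is small, is a uniformly bi-Lipschitz image of a closed square of side $\ell$, and otherwise is $S$ itself. Let $\bar F$ be the mean of $F$ on $V$. The Sobolev--Poincar\'e inequality gives
$$\ell^{-1/2}\|F-\bar F\|_{L^4(V)}\le C\|\nabla F\|_{L^2(V)} .$$
In particular $\dist(\bar F,SO(3))\le\delta+C\|\nabla F\|_{L^2(V)}$. Morrey's inequality, applied to $x\mapsto v(x)-\bar Fx$ on $V$, yields
$$|v(p)-v(p')-\bar F(p-p')|\le C\ell\|\nabla F\|_{L^2(V)},$$
and the estimate follows. For graphs one takes as $V$ the graph over the corresponding subset of the disc, and all the constants are uniform.
\end{proof}

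\begin{theorem}\label{thm:local}
Assume {\rm(H1)--(H3)}, and let $\K$ be a well of level $m$ and radius $\rho$. There are $h_0,\gamma>0$ such that for $h<h_0$ the energy $E_h$ attains its minimum on
$$\mathcal N_h:=\{y\in W^{1,2}(\Omega_h;\R^3):\ d(\hat y,\K)\le2\rho\},$$
and any choice of minimizers $y_h$ has the following properties.
\begin{itemize}
\item[(i)] $E_h(y_h)\to m$ and $d(\hat y_h,\K)\to0$, while $E_h(y)\ge m+\gamma$ if $\rho\le d(\hat y,\K)\le2\rho$. Moreover,
$$E_h(y)\ge E_h(y_h)\qquad\text{whenever }\ d(\hat y,\hat y_h)\le\rho.$$
\item[(ii)] $y_h\in C^\infty(\overline\Omega_h;\R^3)$, $y_h$ solves \eqref{EL}, and $\|\dist(\nabla y_h,SO(3))\|_{L^\infty(\Omega_h)}\to0$.
\item[(iii)] If every element of $\K$ is injective on $S$, then $y_h$ is injective on $\overline\Omega_h$.
\end{itemize}
\end{theorem}
\begin{proof}
\emph{Step 1: reductions.}
For $c_2\ge c_1$ large, the density $W_*:=\min\{W,c_2\dist^2(\cdot,SO(3))\}$ agrees with $W$ near $SO(3)$ and satisfies (H1)--(H3) and \eqref{upper}. Suppose that the theorem holds for $W_*$. By (ii), for small $h$ the two energies agree on the minimizers for $W_*$. Since $W\ge W_*$, the two minimum problems on $\mathcal N_h$ have the same solutions, and the theorem holds for $W$. We may therefore assume \eqref{upper}.

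Let $m_h:=\inf_{\mathcal N_h}E_h$. Theorem \ref{thm:gamma}(ii) gives $\limsup_hm_h\le m$. Arguing by contradiction with Lemma \ref{lem:noconc}, we find $\gamma,h_0>0$ such that, for $h<h_0$,
\begin{equation}\label{small}
y\in\mathcal N_h,\quad E_h(y)\le m+\gamma\qquad\Longrightarrow\qquad d(\hat y,\K)<\rho\quad\text{and}\quad\max_ie_i\le\delta_0^2,
\end{equation}
where the $e_i$ refer to $w=h^{-1}y(h\,\cdot)$. We may also assume that $m_h<m+\gamma$.

\smallskip\noindent\emph{Step 2: existence and regularity.}
Let $y$ be as in \eqref{small}, let $z$ be the minimizer of $\mathcal J_w$ given by Theorem \ref{thm:prox}, and set $Ty(x):=hz(x/h)$. The inequality $\mathcal J_w(z)\le\mathcal J_w(w)$ reads
\begin{equation}\label{descent}
E_h(Ty)+\frac1{2h^5}\|Ty-y\|^2_{L^2(\Omega_h)}\le E_h(y).
\end{equation}
Consequently $d(\widehat{Ty},\hat y)\le Ch^{-1/2}\|Ty-y\|_{L^2(\Omega_h)}\le Ch^2$. If $h_0$ is small, it follows from \eqref{small} that $Ty\in\mathcal N_h$.

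Fix $h<h_0$ and let $(y^n)$ be a minimizing sequence in $\mathcal N_h$. Then $(Ty^n)$ is also a minimizing sequence, and by \eqref{W26} it is bounded in $W^{2,6}(\Omega_h)$ up to translations. A subsequence converges in $C^1(\overline\Omega_h)$. The gradients stay in a compact set on which $W$ is continuous, so the limit is a minimizer.

Let now $y_h$ be any minimizer. Property (i) follows from Lemma \ref{lem:noconc} and \eqref{small}. Since $Ty_h\in\mathcal N_h$, inequality \eqref{descent} forces $Ty_h=y_h$. Thus $z=w$ in \eqref{weak}, which becomes the weak form of \eqref{EL}. Furthermore, \eqref{W26} holds with $\delta=\delta_h:=\max_ie_i^{1/2}$, and $\delta_h\to0$ by Lemma \ref{lem:noconc}. In particular the strain tends to zero uniformly. We have found that $y_h$ is a solution of class $W^{2,6}\subset C^{1,1/2}$ of a problem with smooth data, whose linearization at $y_h$ is strongly elliptic and satisfies the complementing condition. The usual bootstrap with the estimates of \cite{ADN} gives $y_h\in C^\infty(\overline\Omega_h;\R^3)$. This proves (ii).

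\smallskip\noindent\emph{Step 3: injectivity.}
Suppose that, along a sequence $h\to0$, there are minimizers $y_h$ and points $x_h\ne x_h'$ in $\overline\Omega_h$ with $y_h(x_h)=y_h(x_h')$. Put $\ell_h:=|x_h-x_h'|$. Any two points $x,x'\in\overline\Omega_h$ are joined in $\overline\Omega_h$ by a path of length at most $C|x-x'|$; in particular the maps $y_h$ are uniformly Lipschitz. Passing to a subsequence, we have two cases.

If $\ell_h/h$ is bounded, such a path from $x_h$ to $x_h'$ meets a bounded number of the sets $h\overline\omega_i$. By \eqref{W26}, along the path $\nabla y_h$ stays within $C\delta_h$ of a single rotation. Hence $|y_h(x_h)-y_h(x_h')|\ge(1-C\delta_h)\ell_h>0$, a contradiction.

If $\ell_h/h\to\infty$, choose $p_h,p_h'\in S$ at distance at most $Ch$ from $x_h,x_h'$, and let $u_h,F_h$ be as in \eqref{defuh}. By \eqref{approx} and \eqref{W26} we have $|y_h-\bar y_h|\le Ch$ and $\dist(F_h,SO(3))\le C\delta_h$. Thus
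\begin{equation}\label{close}
|u_h(p_h)-u_h(p_h')|\le Ch .
\end{equation}
Up to translations and subsequences, $u_h$ converges uniformly to an element of $\K$, which is injective. Therefore $\ell_h\to0$. By \eqref{locF} and \eqref{noconc}, $\|\nabla F_h\|_{L^2(S\cap B_{C\ell_h}(p_h))}\to0$. Lemma \ref{lem:chord} now gives $|u_h(p_h)-u_h(p_h')|\ge\ell_h/2$ for small $h$, which contradicts \eqref{close}. Hence (iii) holds after decreasing $h_0$.
\end{proof}

\begin{remark}
Since $d(\hat y,\hat y_h)\le2h^{-1}\|y-y_h\|_{L^1(\Omega_h)}$, property (i) contains the local minimality stated in the introduction. It also gives stability in the sense of the energy criterion: an evolution which is continuous in $L^1$, starts in $\mathcal N_h$ and keeps $E_h$ below $m+\gamma$ satisfies $d(\hat y,\K)<\rho$ at all times.
\end{remark}

\section{Bistability and characterization of the everted states}\label{sec:bist}
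It remains to find wells of positive level. We use the following result of Hornung and Vel\v{c}i\'c \cite[Theorem 2.1]{HV}.

\begin{theorem}\label{thm:HV}
Let $g$ be a smooth Riemannian metric with positive Gauss curvature on an open set $U\subset\R^2$. If $u\in W^{2,2}(U;\R^3)$ and $(\nabla u)^T\nabla u=g$ a.e., then $u\in C^\infty(U;\R^3)$.
\end{theorem}

Let $U_1,\dots,U_k$ be distinct connected components of $\{p\in S\setminus\partial S:K(p)>0\}$. For $\sigma\in\{-1,1\}^k$ we define
$$\A_\sigma:=\big\{u\in\A:\ \sigma_j\sgn(\tr\Pi)\,\tr\Pi_u\ge2\sqrt K\ \text{ a.e. on }U_j,\ \ j=1,\dots,k\big\}.$$
These sets are invariant under rigid motions. The identity belongs to $\A_{(1,\dots,1)}$, and the mirror images belong to $\A_{(-1,\dots,-1)}$. We can now state our main result.

\begin{theorem}\label{thm:main}
Assume {\rm(H1)--(H3)}. For every $\sigma$ with $\A_\sigma\ne\emptyset$, the functional $I$ attains its minimum $m_\sigma$ on $\A_\sigma$, the set $\K_\sigma$ of its minimizers is a well, and
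\begin{equation}\label{msigma}
m_\sigma\ge\frac{16c_1}3\sum_{j:\ \sigma_j=-1}\int_{U_j}K\,d\Hs .
\end{equation}
Let $y_h^\sigma$ be smooth local minimizers associated with $\K_\sigma$ by Theorem \ref{thm:local}. If $\sigma\ne\sigma'$ and $M>0$, then for small $h$ the maps $y_h^\sigma$ and $y_h^{\sigma'}$ do not differ by a rigid motion, and every $L^1$-continuous path in $W^{1,2}(\Omega_h;\R^3)$ joining them contains a deformation $y$ with $E_h(y)>M$.

In particular, if $K>0$ at some point of $S$, then for all small $h$ the unloaded shell $\Omega_h$ has a smooth equilibrium which is a local, but not a global, minimizer of the energy.
\end{theorem}
\begin{proof}
Let $u\in\A$. By Theorem \ref{thm:HV}, $\Pi_u$ is continuous on $U_j$, and $|\tr\Pi_u|\ge2\sqrt K>0$ there by \eqref{gauss}. Since $U_j$ is connected, $\tr\Pi_u$ has constant sign on it, and so does $\tr\Pi$. Hence $\A$ is the disjoint union of the sets $\A_\sigma$.

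The inequalities defining $\A_\sigma$ are preserved under the convergence \eqref{cptI}. Thus the minimum $m_\sigma$ is attained. If $u\in\A_\sigma$ and $\sigma_j=-1$, then $|\kappa_u|^2\ge\frac12(\tr\kappa_u)^2\ge8K$ on $U_j$, and \eqref{msigma} follows from \eqref{defI}.

We may assume that $M$ exceeds all the $m_\sigma$. Let $\A_\sigma^M:=\{u\in\A_\sigma:I(u)\le M\}$. We claim that there is $\rho_M>0$ such that
\begin{equation}\label{separ}
d(\A_\sigma^M,\A_{\sigma'}^M)\ge4\rho_M\qquad\text{for }\sigma\ne\sigma'.
\end{equation}
Otherwise there are $u_n\in\A_\sigma^M$ and $u_n'\in\A_{\sigma'}^M$ with $d(u_n,u_n')\to0$. After a common translation, both sequences converge along a subsequence, in the sense of \eqref{cptI}, to the same map. This map belongs to $\A_\sigma\cap\A_{\sigma'}$, which is empty. This proves \eqref{separ}. If $I(u)\le m_\sigma$ and $d(u,\K_\sigma)\le2\rho_M$, then $u\in\A_\sigma$ by \eqref{separ}, and so $u\in\K_\sigma$. Hence $\K_\sigma$ is a well.

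By Theorem \ref{thm:gamma}(i), for small $h$ every $y$ with $E_h(y)\le M$ satisfies $d(\hat y,\A_\sigma^M)<\rho_M$ for some $\sigma=:\sigma(y)$. By \eqref{separ} this label is unique, and it is locally constant on $\{E_h\le M\}$ for the $L^1$ topology. It is invariant under rigid motions, and $\sigma(y_h^\sigma)=\sigma$ for small $h$ by Theorem \ref{thm:local}(i). The assertions on $y_h^\sigma$ and $y_h^{\sigma'}$ follow.

For the last statement we take $k=1$. The class $\A_{-1}$ contains the mirror images, and $m_{-1}>0$ by \eqref{msigma}, whereas the rigid motions have zero energy.
\end{proof}

\begin{remark}\label{rem:CN}
For any $S$ with an elliptic point one can also exclude interpenetration, at the price of regularity. Assume in addition that $W$ is a convex lower semicontinuous function of $(F,\operatorname{cof}F,\det F)$, that $W(F)=+\infty$ for $\det F\le0$, and that $W(F)\ge c|F|^q-C$ with $q>3$. If $J$ is a reflection, the deformation $p+ht\nu(p)\mapsto J(p-ht\nu(p))$ is injective, and its gradient is within $Ch$ of $SO(3)$. For $M$ large and $h$ small it thus has energy less than $M$ and label $(-1,\dots,-1)$. Consider the deformations with $E_h\le M$ and with this label which satisfy the Ciarlet--Ne\v{c}as condition $\int_{\Omega_h}\det\nabla y\,dx\le|y(\Omega_h)|$. By \cite{B1,CN} and the local constancy of the label, they form a sequentially weakly closed subset of $W^{1,q}$, on which $E_h$ attains its minimum. The minimizer is injective almost everywhere, it is not rigid, and it is an $L^1$ local minimizer under this constraint.
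\end{remark}

We conclude with three situations in which Theorem \ref{thm:local}(iii) applies. We call the material \emph{isotropic} if $Q(H)=\mu|\sym H|^2+\frac\lambda2(\tr H)^2$. Then $\mu>0$ and $2\mu+3\lambda>0$ by (H2), and for symmetric endomorphisms $G$ of the tangent plane
\begin{equation}\label{iso}
Q_2(G)=\mu|G|^2+\alpha(\tr G)^2,\qquad\alpha:=\frac{\mu\lambda}{2\mu+\lambda}>-\frac\mu2 .
\end{equation}

\begin{theorem}\label{thm:sphere}
Assume either that $S$ is closed and $K>0$, or that $S$ is contained in the unit sphere and the material is isotropic. Then $\K_{-1}$ is the set of mirror images of $S$, and the local minimizers $y_h^{-1}$ are injective for small $h$. In the second case
$$\lim_{h\to0}E_h(y_h^{-1})=\frac{16}3\,\frac{\mu(2\mu+3\lambda)}{2\mu+\lambda}\,\Hs(S).$$
\end{theorem}
\begin{proof}
In the first case every $u\in\A$ is smooth by Theorem \ref{thm:HV}. By the theorem of Cohn-Vossen and Herglotz \cite{He}, a smooth isometric immersion of a closed surface of positive curvature is the restriction of an isometry of $\R^3$. Hence $\A_{-1}$ consists of the mirror images.

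In the second case we orient $S$ so that $\Pi=Id$. For $u\in\A_{-1}$ we have $\det\Pi_u=1$ and $\tr\kappa_u\le-4$, with equality only where $\Pi_u=-Id$. By \eqref{iso},
$$Q_2(\kappa_u)\ge\big(\tfrac\mu2+\alpha\big)(\tr\kappa_u)^2\ge8(\mu+2\alpha),$$
with equality throughout exactly where $\Pi_u=-\Pi$. Thus $\K_{-1}$ consists of the mirror images, and $m_{-1}=\frac{16}3(\mu+2\alpha)\Hs(S)$. In both cases we conclude by Theorem \ref{thm:local}.
\end{proof}

The next example shows that the topology of a body puts no bound on the number of its stable unloaded states, for any material satisfying (H1)--(H3).

\begin{theorem}\label{thm:bumps}
Let $\phi_1,\dots,\phi_k$ be nonzero smooth functions with disjoint compact supports in the open unit disc, and let $S$ be the graph of $\ep\sum_j\phi_j$ over the closed disc. If $\ep>0$ is small and $h<h_0(\ep)$, then $E_h$ has at least $2^k$ smooth injective local minimizers, no two of which differ by a rigid motion.
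\end{theorem}
\begin{proof}
If $\max\phi_j>0$ and $\eta>0$ is small, the function $\phi_j+\eta|x|^2$ has an interior maximum point in the disc, at which $\det\nabla^2\phi_j>0$. Otherwise we argue with $-\phi_j$. Since $K=0$ away from the supports, there is for every $j$ a component $U_j$ of $\{K>0\}$ lying over the support of $\phi_j$.

For $\sigma\in\{-1,1\}^k$ the map
$$u_\sigma:\ \Big(x,\ep\sum_j\phi_j(x)\Big)\mapsto\Big(x,\ep\sum_j\sigma_j\phi_j(x)\Big)$$
coincides near each point either with the identity or with the reflection in the horizontal plane. Hence $u_\sigma\in\A_\sigma$ and $|\kappa_{u_\sigma}|\le2|\Pi|\le C\ep$. It follows that every $u\in\K_\sigma$ satisfies $\|\nabla R_u\|^2_{L^2(S)}\le CI(u_\sigma)\le C\ep^2$, with $C$ independent of $\ep$. By Lemma \ref{lem:chord}, $u$ is injective if $\ep$ is small. Theorems \ref{thm:local} and \ref{thm:main} give the conclusion.
\end{proof}

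For a tube $K=0$, and the sign invariant is not available. We check directly that the mirror images form a well.

\begin{theorem}\label{thm:tube}
Let $L>0$ and $S=\{(\cos\theta,\sin\theta,x_3):0\le x_3\le L\}$, and let the material be isotropic. Then the set $\K$ of mirror images of $S$ is a well of level $\frac{16\pi}3(\mu+\alpha)L$. Consequently, for small $h$ the tube $\Omega_h$ has a smooth injective everted equilibrium which is a local minimizer of the energy.
\end{theorem}
\begin{proof}
\emph{Step 1: a pointwise inequality.}
Let $\nu$ be the outer normal, so that $\Pi=e_\theta\otimes e_\theta$. For $u\in\A$ we write, in the basis $(e_\theta,e_3)$,
$$-\Pi_u=\begin{pmatrix}k&\xi\\ \xi&l\end{pmatrix},\qquad H:=k+l,\qquad A:=\mu+\alpha .$$
By \eqref{gauss} we have $\xi^2=kl$, so that $l$ lies between $0$ and $H$. A computation gives
$$|\Pi_u+\Pi|^2=(H-1)^2+2l,\qquad Q_2(\kappa_u)-4Ak=A(H-1)^2+2(\mu+2\alpha)l .$$
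We deduce that, for some $c_0>0$,
$$Q_2(\kappa_u)\ge4Ak+c_0|\Pi_u+\Pi|^2 .$$
This is clear if $H\ge0$, since then $l\ge0$. If $H<0$, then $H\le l\le0$, and since $A>|\alpha|$,
$$Q_2(\kappa_u)-4Ak\ge A(H^2+1)+2\alpha H\ge\tfrac12(A-|\alpha|)(H-1)^2\ge\tfrac12(A-|\alpha|)|\Pi_u+\Pi|^2 .$$
A mirror image $u_0$ has $k=1$, $\xi=l=0$ and $Q_2(\kappa_{u_0})=4A$. Therefore
\begin{equation}\label{tube1}
I(u)-I(u_0)\ge\frac23\int_0^L\Big[4A\Big(\int_0^{2\pi}k\,d\theta-2\pi\Big)+c_0b^2\Big]dx_3,\qquad b^2:=\int_0^{2\pi}|\Pi_u+\Pi|^2d\theta .
\end{equation}

\smallskip\noindent\emph{Step 2: the closing condition.}
If $\K$ is not a well, then after rigid motions there are $u_n\in\A\setminus\K$ with $I(u_n)\le I(u_0)$ and $d(u_n,u_0)\to0$. By \eqref{cptI}, $R_{u_n}\rightharpoonup R_{u_0}$ in $W^{1,2}(S)$. The trace inequality $\|f(\cdot,x_3)\|^2_{L^2(0,2\pi)}\le C\|f\|_{L^2(S)}\|f\|_{W^{1,2}(S)}$ shows that
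\begin{equation}\label{trace}
\sup_{x_3}\|R_{u_n}(\cdot,x_3)-R_{u_0}(\cdot,x_3)\|_{L^2(0,2\pi)}\to0 .
\end{equation}
Let $\ep:=c_0/(8A)$. We claim that for $u=u_n$ with $n$ large, and for a.e.\ $x_3$,
\begin{equation}\label{tube2}
\int_0^{2\pi}k\,d\theta-2\pi\ge-\ep b^2 .
\end{equation}
By \eqref{tube1}, the claim implies $\Pi_{u_n}=-\Pi$. Then $u_n\in\K$, which is the desired contradiction.

If $b\ge b_1:=\sqrt{2\pi}/\ep$, then \eqref{tube2} follows from the Cauchy--Schwarz inequality. Consider the circles on which $b<b_1$. There $R_{u_n}(\cdot,x_3)$ is bounded in $W^{1,2}(0,2\pi)$, so by \eqref{trace} we have $|R_{u_n}-R_{u_0}|\le\eta_n$ on all these circles, with $\eta_n\to0$. On one such circle let
$$T:=R_{u_n}e_\theta,\qquad N:=R_{u_n}\nu,\qquad Z:=T\times N.$$
By \eqref{gauss}, $T'=kN$ and $Z'=-\xi N$, where the prime denotes $\partial_\theta$. Put $e:=Z(0)$, $T_e:=T\cdot e$ and $N_e:=N\cdot e$. Since $T$ and $N$ are orthogonal to $Z$,
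\begin{equation}\label{asmall}
a:=\sup_\theta(|T_e|+|N_e|)\le2\sup_\theta|Z-e|\le C\min\{\eta_n,b\}.
\end{equation}
For $n$ large the projection of $T$ on the plane orthogonal to $e$ winds once around the origin in the positive direction, as it does for $u_0$. Its angular velocity is $(T\times T')\cdot e/(1-T_e^2)$, and $Z\cdot e=(1-T_e^2-N_e^2)^{1/2}$. Hence
$$2\pi=\int_0^{2\pi}\frac{k\,Z\cdot e}{1-T_e^2}\,d\theta=\int_0^{2\pi}k\Big(1+\frac12(T_e^2-N_e^2)\Big)d\theta+O(a^4).$$
Using $T_e'=kN_e$ and $\|k-1\|_{L^2}\le b<b_1$, we obtain
$$\int_0^{2\pi}k\,d\theta-2\pi=\frac12\int_0^{2\pi}\big((T_e')^2-T_e^2\big)\,d\theta+O(a^2b+a^4).$$
The curve $u_n(\cdot,x_3)$ is closed, so $T_e$ has mean zero, and the last integral is nonnegative by Wirtinger's inequality. By \eqref{asmall} the error is at most $C\eta_nb^2$. This proves \eqref{tube2}, and hence $\K$ is a well. The last assertion follows from Theorem \ref{thm:local}.
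\end{proof}

\begin{thebibliography}{99}

\bibitem{ADN} S. Agmon, A. Douglis, L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II, \emph{Comm. Pure Appl. Math.} 17 (1964), 35--92.

\bibitem{An} S. S. Antman, The eversion of thick spherical shells, \emph{Arch. Rational Mech. Anal.} 70 (1979), 113--123.

\bibitem{B1} J. M. Ball, Convexity conditions and existence theorems in nonlinear elasticity, \emph{Arch. Rational Mech. Anal.} 63 (1977), 337--403.

\bibitem{B2} J. M. Ball, Some open problems in elasticity, in \emph{Geometry, Mechanics, and Dynamics}, Springer, New York, 2002, 3--59.

\bibitem{BJ} J. M. Ball, R. D. James, Incompatible sets of gradients and metastability, \emph{Arch. Ration. Mech. Anal.} 218 (2015), 1363--1416.

\bibitem{CN} P. G. Ciarlet, J. Ne\v{c}as, Injectivity and self-contact in nonlinear elasticity, \emph{Arch. Rational Mech. Anal.} 97 (1987), 171--188.

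\bibitem{E} J. L. Ericksen, Inversion of a perfectly elastic spherical shell, \emph{Z. Angew. Math. Mech.} 35 (1955), 382--385.

\bibitem{FJMM} G. Friesecke, R. D. James, M. G. Mora, S. M\"uller, Derivation of nonlinear bending theory for shells from three-dimensional nonlinear elasticity by Gamma-convergence, \emph{C. R. Math. Acad. Sci. Paris} 336 (2003), 697--702.

\bibitem{FJM} G. Friesecke, R. D. James, S. M\"uller, A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity, \emph{Comm. Pure Appl. Math.} 55 (2002), 1461--1506.

\bibitem{FJM2} G. Friesecke, R. D. James, S. M\"uller, A hierarchy of plate models derived from nonlinear elasticity by Gamma-convergence, \emph{Arch. Ration. Mech. Anal.} 180 (2006), 183--236.

\bibitem{He} G. Herglotz, \"Uber die Starrheit der Eifl\"achen, \emph{Abh. Math. Sem. Univ. Hamburg} 15 (1943), 127--129.

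\bibitem{HV} P. Hornung, I. Vel\v{c}i\'c, Regularity of intrinsically convex $W^{2,2}$ surfaces and a derivation of a homogenized bending theory of convex shells, \emph{J. Math. Pures Appl.} 115 (2018), 1--23; arXiv:1506.02571.

\bibitem{KS} R. V. Kohn, P. Sternberg, Local minimisers and singular perturbations, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 111 (1989), 69--84.

\bibitem{Mo} J.-J. Moreau, Proximit\'e et dualit\'e dans un espace hilbertien, \emph{Bull. Soc. Math. France} 93 (1965), 273--299.

\bibitem{MS} S. M\"uller, V. \v{S}ver\'ak, On surfaces of finite total curvature, \emph{J. Differential Geom.} 42 (1995), 229--258.

\bibitem{Po} A. V. Pogorelov, \emph{Bendings of Surfaces and Stability of Shells}, Amer. Math. Soc., Providence, 1988.

\bibitem{PS} K. D. E. Post, J. Sivaloganathan, On homotopy conditions and the existence of multiple equilibria in finite elasticity, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 127 (1997), 595--614.

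\bibitem{SV} A. Schiaffino, V. Valente, Everted equilibria of a spherical cap: a singular perturbation method, \emph{RAIRO Mod\'el. Math. Anal. Num\'er.} 23 (1989), 179--187.

\bibitem{SS} D. E. Spector, S. J. Spector, Uniqueness of equilibrium with sufficiently small strains in finite elasticity, \emph{Arch. Ration. Mech. Anal.} 233 (2019), 409--449.

\bibitem{Sr} L. S. Srubshchik, On the problem of nonstiffness in the nonlinear theory of shallow shells, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 36 (1972).

\bibitem{Sv} V. \v{S}ver\'ak, On regularity for the Monge--Amp\`ere equation without convexity assumptions, preprint, Heriot-Watt University, 1991.

\bibitem{Sz} A. J. Szeri, On the everted state of spherical and cylindrical shells, \emph{Quart. Appl. Math.} 48 (1990), 49--58.

\bibitem{TJHV} M. Taffetani, X. Jiang, D. P. Holmes, D. Vella, Static bistability of spherical caps, \emph{Proc. R. Soc. A} 474 (2018), 20170910.

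\bibitem{Ta} A. Taheri, Local minimizers and quasiconvexity -- the impact of topology, \emph{Arch. Ration. Mech. Anal.} 176 (2005), 363--414.

\bibitem{Tr} C. Truesdell, Some challenges offered to analysis by rational thermomechanics, in \emph{Contemporary Developments in Continuum Mechanics and Partial Differential Equations}, North-Holland, Amsterdam, 1978, 495--603.

\bibitem{V} T. Valent, \emph{Boundary Value Problems of Finite Elasticity}, Springer, New York, 1988.

\bibitem{Z} K. Zhang, Energy minimizers in nonlinear elastostatics and the implicit function theorem, \emph{Arch. Rational Mech. Anal.} 114 (1991), 95--117.

\end{thebibliography}
\end{document}
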